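\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=2cm,bottom=2.3cm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\dE}{\mathbb{E}}
\newcommand{\dN}{\mathbb{N}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
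\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\dist}{dist}

\title{The Palis dichotomy for smooth iterated function systems\\ in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider iterated function systems made of finitely many $C^r$ contractions of a ball of $\dR^d$, with arbitrary overlaps. We prove that, for an open and dense set of such systems, the attractor either has box dimension less than $d$ or is the closure of its interior, according to the sign of the pressure of the Jacobian. This holds for all $d\geq1$ and $1\leq r\leq\infty$, with no assumption of conformality, domination or strong contraction. The interior points come from a covering property, and therefore survive perturbation. In the proof, we first obtain a density for the solution of a distributional fixed-point equation attached to a subsystem. We then turn this density into a covering, by a random deformation of one additional branch.
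\end{abstract}

\section{Introduction and main results}

\paragraph{Context}
Let $X$ be the closed unit ball of $\dR^d$, let $N\geq2$ and $r\in\{1,2,\ldots,\infty\}$. We denote by $\cI^r$ the space of all $N$-tuples $\Phi=(f_1,\ldots,f_N)$ of $C^r$ embeddings $f_i:X\to\Int X$ with $\max_X\|Df_i\|<1$, endowed with the $C^r$ topology. Such an iterated function system (IFS) has an attractor \cite{Hu}, which is the unique non-empty compact set $K=K(\Phi)$ such that
\[
K=f_1(K)\cup\cdots\cup f_N(K).
\]
For a word $w=w_1\cdots w_n$ over $\{1,\ldots,N\}$, we write $|w|=n$ and $f_w=f_{w_1}\circ\cdots\circ f_{w_n}$. The cylinders $f_w(X)$ of generation $n$ cover $K$, and the sum of their volumes grows at the rate
\begin{equation}\label{eq:pressure}
P(\Phi)=\lim_{n\to\infty}\frac1n\log\sum_{|w|=n}\vol\bigl(f_w(X)\bigr),
\end{equation}
called the pressure of the Jacobian. If $P(\Phi)<0$, then $K$ has zero volume. If $P(\Phi)>0$, the cylinders overlap heavily, and one expects $K$ to have interior points. This may fail for particular systems, even when $K$ has positive volume \cite{CJPPS}. The problem is to decide whether it is true generically. It is the counterpart for IFS of the conjecture of Palis \cite{Pa} that the arithmetic difference of two generic regular Cantor sets either has measure zero or contains an interval. See \cite{PS00} for related questions on self-similar sets.

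Much more is known about dimension and volume than about interior. On the line, the expected dimension formula holds for a $C^2$ open and dense set of analytic systems, by Rapaport \cite{Ra} and B\'ar\'any, Kolossv\'ary and Troscheit \cite{BKT}. Dimension formulas for non-conformal nonlinear systems appear in \cite{FS,LPTX}. For affine systems whose linear parts $A_i$ have norm less than $1/2$, the condition $\sum|\det A_i|>1$, that is $P>0$, gives positive volume for almost all translations \cite{JPS}. The classical Fourier approach to interior points \cite{PSch} requires much more than $P>0$. For commuting $A_i$, for instance, Feng and Feng \cite{FF} obtain them under the condition $\sum|\det A_i|^2>1$. The natural threshold has been reached for random self-similar sets on the line, where every cylinder receives its own independent displacement \cite{DSSS}.

The conjecture of Palis itself was proved by Moreira and Yoccoz \cite{MY}. Their method has been adapted to conformal Cantor sets in the plane \cite{AMZ}, to horseshoes with a one-dimensional weak stable direction \cite{MS}, and, in the $C^1$ topology, to affine horseshoes of nearly maximal entropy \cite{ACW}. These works rely on a conformal or affine geometry in the relevant directions. They also use the fact that the cylinders of a Cantor set or a horseshoe are disjoint, and so can be moved separately. Neither feature is available in $\cI^r$. To our knowledge, the problem has remained open even for $d=1$.

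\paragraph{Our contributions}
We solve the problem in every dimension. We say that $\Phi$ has the \emph{covering property} if there are a non-empty compact set $R\subset\Int X$ and a finite set $\cW$ of non-empty words such that
\begin{equation}\label{eq:covering}
R\subset\bigcup_{w\in\cW}f_w(\Int R).
\end{equation}
This condition forces $R\subset K$, for $\Phi$ and for all nearby systems (Lemma~\ref{lem:covering}). Our main result is the following.

\begin{thm}\label{thm:main}
Let $d\geq1$, $N\geq2$ and $1\leq r\leq\infty$. In the open set $\{\Phi\in\cI^r:P(\Phi)>0\}$, the systems with the covering property form an open and dense subset.
\end{thm}

The threshold is sharp, and we obtain a dichotomy on the whole space.

\begin{thm}\label{thm:dichotomy}
There is an open and dense subset of $\cI^r$, every element $\Phi$ of which satisfies one of the following:
\begin{itemize}
\item $P(\Phi)<0$, and $K(\Phi)$ has upper box dimension less than $d$;
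\item $P(\Phi)>0$, $K(\Phi)$ is the closure of its interior, and some fixed ball is contained in the attractor of every system of $\cI^1$ which is $C^0$ close to $\Phi$.
\end{itemize}
\end{thm}

Both theorems are proved in Section~\ref{sec:proofs}. Since polynomial systems are dense in $\cI^r$, they remain true in the spaces of polynomial or real-analytic systems, endowed with any $C^r$ topology.

\paragraph{Dimension $1$ and higher dimensions}
When $d=1$, the condition $P(\Phi)>0$ means that the conformality dimension of $\Phi$ exceeds $1$. In this regime, \cite{Ra,BKT} show that the attractor of a generic analytic system has dimension $1$. Theorem~\ref{thm:main} shows that it contains an interval.

When $d\geq2$, we assume nothing about the products $Df_w$ apart from the growth of their determinants. The covering property is also the mechanism behind the blenders of Bonatti and D\'iaz \cite{BD}, see \cite{NP,BCP}. Berger has conjectured that hyperbolic sets are typically blenders when their entropy is large compared with their contraction. We refer to Biebler \cite{Bi} for the statement, and for results in which interior is replaced by positive measure. Theorem~\ref{thm:main} is an open and dense form of this prediction for IFS.

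\paragraph{From a fixed-point equation to a covering}
In Section~\ref{sec:prelim}, we extract a finite set $\cA$ of words which keeps a surplus of volume, and whose orbits avoid the periodic points of small period. In Section~\ref{sec:fixed-point}, we study the equation
\begin{equation}\label{eq:fixed-point}
U\overset{\mathcal L}{=}f_A(U),
\end{equation}
where $A$ is a random word of $\cA$, independent of $U$. After a first perturbation, its solution has a square-integrable density. Moreover, the set where this density is positive overlaps its image by an additional branch $f_c$, which can be deformed without affecting $\cA$. This part uses the transversality method \cite{PoS,PS96}, with an $L^2$ recursion in the spirit of Tsujii \cite{Ts}.

In Section~\ref{sec:random}, we deform $f_c$ at random. The idea of establishing a recurrence condition such as \eqref{eq:covering} through a random perturbation and a union bound over a net is due to Moreira and Yoccoz \cite{MY}. What is new is the way we produce independent trials. Along a single orbit of length $n$ of the subsystem, the branch $f_c$ can be tried a linear number of times. By the Lebesgue density theorem, each trial fails with an arbitrarily small probability. This is enough to beat a net of exponential size, whatever the exponential rate. Consequently we never have to rescale a cylinder or to control its shape.

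\section{Pressure, coverings and subsystems}\label{sec:prelim}

\subsection{First properties}

We write $B(x,\delta)$ for the open Euclidean ball. Given $\Phi\in\cI^1$, we fix $\lambda<1<L$ such that $\|Df_i\|<\lambda$ and $\|(Df_i)^{-1}\|<L$ on $X$. If $f:X\to\dR^d$ is a $C^1$ embedding with $\|(Df)^{-1}\|\leq M$, then lifting the segments issued from $f(y)$ gives
\begin{equation}\label{eq:open}
f\bigl(B(y,\delta)\bigr)\supset B\bigl(f(y),\delta/M\bigr)\qquad\text{whenever }B(y,\delta)\subset X.
\end{equation}
For an infinite word $w$, the maps $f_{w_1\cdots w_n}$ converge uniformly to a constant. We denote this constant by $\pi(w)$, and we set $f_w\equiv\pi(w)$.

For a finite word $w$, let $J_w$ and $\overline J_w$ be the minimum and the maximum of $|\det Df_w|$ on $X$. The functions $\log|\det Df_i|$ are uniformly continuous and the $f_i$ are contractions, so that $\log(\overline J_w/J_w)=o(|w|)$, uniformly in $w$. Moreover, $J_{uv}\geq J_uJ_v$ and $\overline J_{uv}\leq\overline J_u\overline J_v$. Hence the limit \eqref{eq:pressure} exists, and
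\[
P(\Phi)=\sup_{n\geq1}\frac1n\log\sum_{|w|=n}J_w=\inf_{n\geq1}\frac1n\log\sum_{|w|=n}\overline J_w,
\]
where the supremum and the infimum are also limits. In particular, $P$ is continuous on $\cI^1$.

The next lemma is standard. We include its short proof.

\begin{lem}\label{lem:covering}
Assume that $\Phi$ satisfies \eqref{eq:covering}. Then $R\subset K$, and $K$ is the closure of its interior. Furthermore, every $\widetilde\Phi\in\cI^1$ which is $C^0$ close to $\Phi$ satisfies \eqref{eq:covering} with the same $R$ and $\cW$.
\end{lem}

\begin{proof}
By iterating \eqref{eq:covering}, we see that each point of $R$ lies in cylinders of arbitrarily large generation, hence in $K$. Since $\Int R\neq\varnothing$, every set $f_w(K)\subset K$ has interior points. The interior of $K$ is therefore dense in $K$.

By compactness, there is $\delta>0$ such that $R$ is covered by the sets $f_w(V)$, $w\in\cW$, where $V=\{y:\overline B(y,\delta)\subset\Int R\}$. If $\widetilde\Phi$ is $C^0$ close to $\Phi$, then for $w\in\cW$ the map $f_w^{-1}\circ\widetilde f_w$ is defined on $R$ and moves points by at most $\delta$. For $y\in V$, Brouwer's theorem applied to $z\mapsto y+z-f_w^{-1}(\widetilde f_w(z))$ on $\overline B(y,\delta)$ gives $z\in\Int R$ with $\widetilde f_w(z)=f_w(y)$.
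\end{proof}

\subsection{A subsystem avoiding a finite set}

In what follows, the suffixes of a word include the word itself and the empty word, for which $f_\varnothing=\id$.

\begin{lem}\label{lem:subsystem}
Assume that $P(\Phi)>0$ and that $f_1,f_2$ have distinct fixed points. Let $F\subset X$ be finite. There exist a closed ball $Y\subset\Int X$ and a set $\cA$ of words of a common positive length such that
\begin{enumerate}[label={\rm(\roman*)}]
\item $f_a(X)\subset\Int Y$ for all $a\in\cA$;
\item $\sum_{a\in\cA}J_a>1$;
\item the union $\Omega$ of the sets $f_v(Y)$, over all suffixes $v$ of words of $\cA$, is disjoint from $F$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cB$ be the set of all words of length $k$, where $k$ is so large that $\Lambda:=\sum_{b\in\cB}J_b>1$ and $f_1^k(X)\cap f_2^k(X)=\varnothing$. Let $B_1,B_2,\ldots$ be independent words with $\dP(B_j=b)=J_b/\Lambda$. Every point lies outside at least one of the sets $f_b(X)$, $b\in\cB$. Conditioning successively on $B_1,B_2,\ldots$ and using injectivity, we get
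\begin{equation}\label{eq:miss}
\dP\bigl(x\in f_{B_1\cdots B_j}(X)\bigr)\leq\theta^j\qquad(x\in X,\ j\geq1),
\end{equation}
with $\theta=1-\min_bJ_b/\Lambda<1$.

Let $F'$ be the finite set $\bigcup_{|v|\leq k}f_v^{-1}(F)$, and choose $j_0$ with $\#F'\sum_{j>j_0}\theta^j\leq1/4$. The attractor contains the Cantor set generated by $f_1^k$ and $f_2^k$, so it is uncountable. Thus there is $z\in K$ such that $f_w(z)\notin F'$ for all finite words $w$. Let $Y\subset\Int X$ be a closed ball centred at $z$, so small that $f_w(Y)\cap F'=\varnothing$ whenever $|w|\leq kj_0$. Choose a word $u$ with $f_u(X)\subset\Int Y$, and let $F''$ be the union of the sets $f_v^{-1}(F)$ over the suffixes $v$ of $u$.

Call $W=B_1\cdots B_n$ admissible if
\[
f_W(X)\cap F''=\varnothing\qquad\text{and}\qquad f_{B_{n-j+1}\cdots B_n}(Y)\cap F'=\varnothing\quad\text{for }0\leq j\leq n.
\]
By \eqref{eq:miss}, this fails with probability at most $\#F''\theta^n+1/4$, which is less than $1/2$ for large $n$. Let $\cA$ be the set of the words $uW$ with $W$ admissible. Then (i) follows from the choice of $u$, and (iii) from the definitions of $F'$ and $F''$. Finally, $\sum_{a\in\cA}J_a\geq J_u\Lambda^n/2$, which exceeds $1$ for large $n$.
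\end{proof}

\section{The fixed-point equation of a perturbed subsystem}\label{sec:fixed-point}

Let $\cA$ be a finite set of non-empty words and $(p_a)_{a\in\cA}$ a positive probability vector. If $A$ has law $(p_a)$, the unique solution of \eqref{eq:fixed-point} is the law $\nu$ of $\pi(\omega)$, where $\omega\in\cA^\dN$ has independent coordinates of law $(p_a)$. Here and below, a sequence of words is identified with its concatenation. The purpose of this section is to prove the following result.

\begin{prop}\label{prop:branch}
Let $r<\infty$ and let $\cU$ be a non-empty open subset of $\{\Phi\in\cI^r:P(\Phi)>0\}$. There exist a $C^\infty$ system $\Phi\in\cU$, a set $\cA$ with weights $(p_a)$ as above, a non-empty word $c$, a number $\gamma>0$ and a ball $D=B(y_*,2\delta_0)$ with $\overline D\subset\Int X$, such that:
\begin{enumerate}[label={\rm(\roman*)}]
\item $\nu$ has a density $\rho\in L^2(\dR^d)$;
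\item the set $S=\{\rho\geq\gamma\}$ satisfies $\nu\bigl(f_c(S\cap B(y_*,\delta_0))\bigr)>0$;
\item to each $C^\infty$ diffeomorphism $h$ of $D$, equal to the identity outside a compact subset of $D$ and $C^r$ close to the identity, corresponds a $C^\infty$ system $\widetilde\Phi\in\cU$ with
\begin{equation}\label{eq:deformed}
\widetilde f_{wc}=f_w\circ f_c\circ h\quad\text{on }D,\qquad\text{for all }w\in\cA^j,\ j\geq0.
\end{equation}
Moreover, $\widetilde\Phi\to\Phi$ in $\cI^r$ as $h\to\id$ in $C^r$.
\end{enumerate}
\end{prop}

\subsection{A transversal family}\label{sec:family}

We start from a polynomial system $\Phi\in\cU$. After translating $f_1$ slightly, we may assume that $f_1$ and $f_2$ have distinct fixed points. Choose an integer $H\geq1$ with $2\lambda^H/(1-\lambda)\leq1/2$. We apply Lemma~\ref{lem:subsystem} to the set $F$ of the fixed points of the maps $f_v$, $1\leq|v|\leq H$, and obtain $Y$, $\cA$ and $\Omega$.

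Since $\Omega$ is compact and disjoint from $F$, there is $\ell>0$ such that
\begin{equation}\label{eq:no-return}
|f_v(x)-x|>10\ell\qquad(x\in\Omega,\ 1\leq|v|\leq H).
\end{equation}
The fixed point of $f_1$ belongs to $F$, so there is also a word $e=11\cdots1$ such that $f_e(X)\cap\Omega=\varnothing$. We take the weights $p_a=J_a/\sum_{b\in\cA}J_b$, for which $\sum_ap_a^2/J_a=1/\sum_aJ_a<1$.

Let $\cQ\subset X$ be a finite set such that each point of $X$ is within distance $\ell$ of $\cQ$. For $q\in\cQ$, let $\varphi_q:\dR^d\to[0,1]$ be a smooth function, equal to $1$ on $\overline B(q,2\ell)$ and to $0$ outside $B(q,3\ell)$. We define $\Phi^t$ by
\[
f_i^t(x)=f_i(x)+\sum_{q\in\cQ}\varphi_q(x)\,t_{i,q},\qquad t=(t_{i,q})\in T:=\overline B(0,\kappa)^{\{1,\ldots,N\}\times\cQ}.
\]
Objects associated with $\Phi^t$ carry a superscript $t$, while $Y$, $\cA$ and $(p_a)$ stay fixed. For every word $w$, finite or not,
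\begin{equation}\label{eq:displacement}
\sup_X|f_w^t-f_w|\leq\frac{\#\cQ}{1-\lambda}\max_{i,q}|t_{i,q}|.
\end{equation}
We choose $\kappa\in(0,\ell)$ so small that, for some $\theta_0<1$ and all $t\in T$:
\begin{itemize}
\item $\Phi^t\in\cU$, $\|Df_i^t\|<\lambda$ and $\|(Df_i^t)^{-1}\|<L$;
\item the right-hand side of \eqref{eq:displacement} is at most $\ell$;
\item $f_a^t(X)\subset\Int Y$ for $a\in\cA$, and $f_e^t(X)\cap\Omega^t=\varnothing$;
\item $\sum_{a\in\cA}p_a^2/J_a^t\leq\theta_0$.
\end{itemize}
We denote by $\dP_T$ the uniform probability on $T$, and by $\dE_T$ the corresponding expectation.

To a non-empty word $w$, finite or not, and a point $y\in X$, we attach the points $x_l^t=f^t_{w_{l+1}w_{l+2}\cdots}(y)$, for the integers $0\leq l\leq|w|$. We write $x_l=x_l^0$. We say that $(w,y)$ is \emph{regular} if $x_l\in\Omega$ for $1\leq l\leq\min(H,|w|)$.

\begin{lem}\label{lem:transversality}
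Let $(w,y)$ and $(w',y')$ be regular, with $w_1\neq w'_1$, and let $Z(t)=f_w^t(y)-f_{w'}^t(y')$. For $0<\delta\leq\kappa/2$,
\begin{equation}\label{eq:upper}
\dP_T(|Z|<\delta)\leq(4\delta/\kappa)^d.
\end{equation}
If in addition $|Z(0)|\leq\kappa/8$, then
\begin{equation}\label{eq:lower}
\dP_T(|Z|<\delta)\geq c_0\delta^d,
\end{equation}
where $c_0>0$ depends only on the family $(\Phi^t)_{t\in T}$.
\end{lem}

\begin{proof}
If $|Z(0)|>3\ell$, then $|Z|>\ell$ on $T$ and there is nothing to prove. Assume that $|Z(0)|\leq3\ell$. Let $i=w_1$, and choose $q\in\cQ$ with $|x_1-q|\leq\ell$. By the chain rule,
\begin{equation}\label{eq:derivative}
\frac{\partial x_0^t}{\partial t_{i,q}}=\sum_{l\geq1:\ w_l=i}\varphi_q(x_l^t)\,Df^t_{w_1\cdots w_{l-1}}(x_{l-1}^t).
\end{equation}
The term of index $l$ has norm at most $\lambda^{l-1}$, so the formula extends to infinite words by uniform convergence. The same formula holds for $(w',y')$, whose points we mark with a prime.

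The term $l=1$ is the identity matrix for $w$, and it is absent for $w'$. We claim that for both words, the terms $2\leq l\leq H+1$ vanish. If $w_l=i$ and $\varphi_q(x_l^t)\neq0$, then $|x_l-x_1|\leq5\ell$, and applying $f_i$ gives $|x_{l-1}-x_0|\leq5\ell$. This contradicts \eqref{eq:no-return}, since $x_{l-1}\in\Omega$ and $x_0=f_{w_1\cdots w_{l-1}}(x_{l-1})$. Likewise, a non-zero term for $w'$ gives $|x'_{l-1}-x_0|\leq5\ell$. Then $|x'_{l-1}-x'_0|\leq8\ell$, again in contradiction with \eqref{eq:no-return}. By the choice of $H$, we conclude that
\begin{equation}\label{eq:near-id}
\Bigl\|\frac{\partial Z}{\partial t_{i,q}}-I_d\Bigr\|\leq\frac12\qquad\text{on }T.
\end{equation}

Freeze all the coordinates except $s=t_{i,q}$, and call $z(s)$ the resulting value of $Z$. By \eqref{eq:near-id}, we have $|z(s)-z(s')|\geq|s-s'|/2$. The set $\{|z|<\delta\}$ thus has diameter at most $4\delta$, which proves \eqref{eq:upper}.

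Assume now that $|Z(0)|\leq\kappa/8$. By \eqref{eq:displacement}, we have $|z(0)|\leq\kappa/4$ as soon as the frozen coordinates lie in a certain fixed neighbourhood of $0$. In that case $s\mapsto s-z(s)$ is a contraction of $\overline B(0,\kappa/2)$ into itself, and $z$ has a zero $s_0$ in this ball. We then have $|z|<\delta$ on $B(s_0,2\delta/3)\subset B(0,\kappa)$, and \eqref{eq:lower} follows.
\end{proof}

\subsection{Existence of a density}

If $g$ is a density on $X$ and $f$ is an embedding, we denote by $f_*g$ the density of the image measure. We shall use the following elementary fact twice. If $U$ and $U'$ are independent with densities $g,g'\in L^2$, then $U-U'$ has a continuous density, which is bounded by $\|g\|_2\|g'\|_2$ and equals $\langle g,g'\rangle$ at the origin. Hence
\begin{equation}\label{eq:correlation}
\frac{\dP(|U-U'|<\delta)}{\vol B(0,\delta)}\leq\|g\|_2\|g'\|_2
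\qquad\text{and}\qquad
\lim_{\delta\to0}\frac{\dP(|U-U'|<\delta)}{\vol B(0,\delta)}=\langle g,g'\rangle.
\end{equation}

\begin{lem}\label{lem:density}
For almost every $t\in T$, the measure $\nu^t$ has a density $\rho^t$. Moreover, $\dE_T\|\rho^t\|_2^2<\infty$.
\end{lem}

\begin{proof}
We iterate \eqref{eq:fixed-point} from the uniform density $\rho_0^t$ on $Y$, by setting
\[
\rho_{n+1}^t=\sum_{a\in\cA}p_a\,(f_a^t)_*\rho_n^t.
\]
Thus $\rho_n^t$ is the density of $f^t_{\omega_1\cdots\omega_n}(V)$, where $V$ is uniform on $Y$ and independent of $\omega$. These densities are bounded functions, and the corresponding laws converge weakly to $\nu^t$.

We expand $\|\rho_{n+1}^t\|_2^2$. A change of variables gives $\|(f_a^t)_*g\|_2^2\leq\|g\|_2^2/J_a^t$, so the diagonal terms contribute at most $\theta_0\|\rho_n^t\|_2^2$. For $a\neq a'$, write $a=uv$ and $a'=uv'$ with $v_1\neq v'_1$. A change of variables by $f_u^t$ gives
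\[
\bigl\langle(f_a^t)_*\rho_n^t,(f_{a'}^t)_*\rho_n^t\bigr\rangle\leq L^{d|u|}\bigl\langle(f_v^t)_*\rho_n^t,(f_{v'}^t)_*\rho_n^t\bigr\rangle.
\]
For $w\in\cA^n$ and $y\in Y$, the pairs $(vw,y)$ and $(v'w,y)$ are regular, since all their points lie in $\Omega$. By \eqref{eq:correlation}, Fatou's lemma, Fubini's theorem and \eqref{eq:upper}, the last scalar product has expectation at most $(4/\kappa)^d/\vol X$. Therefore
\[
\dE_T\|\rho_{n+1}^t\|_2^2\leq\theta_0\,\dE_T\|\rho_n^t\|_2^2+C,
\]
with $C$ independent of $n$, and these expectations are bounded. By Fatou's lemma, $\liminf_n\|\rho_n^t\|_2^2$ is integrable on $T$. Whenever it is finite, weak compactness in $L^2$ shows that $\nu^t$ has a density whose squared norm is at most this lower limit.
\end{proof}

\subsection{An additional branch}

We now look for a word which ends with $e$, so that it passes outside $\Omega$, and whose image nevertheless overlaps the subsystem.

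\begin{lem}\label{lem:overlap}
There exist $t\in T$ and a word $c=c'e$, where $c'$ is a non-empty concatenation of words of $\cA$, such that $\rho^t\in L^2$ and $\nu^t\bigl(f_c^t(\{\rho^t>0\})\bigr)>0$.
\end{lem}

\begin{proof}
We first work at $t=0$. The sets $K_n=\bigcup_{w\in\cA^n}f_w(Y)$ are compact, have positive volume, and decrease to $K_\cA=\pi(\cA^\dN)$. If the sets $f_a(K_\cA)$, $a\in\cA$, were pairwise disjoint, so would be the sets $f_a(K_n)$ for large $n$. We would get $\vol K_n\geq\vol K_{n+1}\geq\sum_aJ_a\vol K_n$, which is impossible. Hence there are distinct words $a,a'\in\cA$ and $\tau,\tau'\in\cA^\dN$ with $\pi(a\tau)=\pi(a'\tau')$. Write $a=uv$ and $a'=uv'$ with $v_1\neq v'_1$. By injectivity, $\pi(v\tau)=\pi(v'\tau')$.

Fix $n>H$ with $4\lambda^n\leq\kappa/8$, and let $b=\tau_1\cdots\tau_n$ and $b'=\tau'_1\cdots\tau'_n$. For $\omega,\omega'\in\cA^\dN$, consider the infinite words
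\[
w=vb\,\omega\qquad\text{and}\qquad w'=v'b'e\,\omega'.
\]
Both give regular pairs. For $w'$, this is because $f_{\tau'_n}(X)\subset Y$ and $n>H$. Moreover, $|\pi(w)-\pi(w')|\leq4\lambda^n$, so that \eqref{eq:lower} applies to $Z(t)=\pi^t(w)-\pi^t(w')$.

Now let $\omega$ and $\omega'$ be independent, both with independent coordinates of law $(p_a)$. For almost every $t$, the variables $\pi^t(w)$ and $\pi^t(w')$ have densities $g^t=(f^t_{vb})_*\rho^t$ and $g'^t=(f^t_{v'b'e})_*\rho^t$. The product of their $L^2$ norms is at most a constant times $\|\rho^t\|_2^2$, which is integrable by Lemma~\ref{lem:density}. By \eqref{eq:correlation}, dominated convergence and \eqref{eq:lower},
\[
\dE_T\langle g^t,g'^t\rangle\geq c_0/\vol X>0.
\]
Choose $t$ such that $\rho^t\in L^2$ and $\langle g^t,g'^t\rangle>0$, and let $c=a'b'e$. Taking images by $f_u^t$, we see that $(f^t_{ab})_*\rho^t$ and $(f_c^t)_*\rho^t$ are simultaneously positive on a set of positive volume. Iterating \eqref{eq:fixed-point} shows that $\rho^t$ dominates a positive multiple of $(f^t_{ab})_*\rho^t$, and the lemma follows.
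\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:branch}]
We take $t$ and $c$ from Lemma~\ref{lem:overlap}, and from now on we write $\Phi,\nu,\rho,\Omega$ for $\Phi^t,\nu^t,\rho^t,\Omega^t$. We choose a Borel version of $\rho$ which vanishes outside $Y$. Property (i) holds.

For $\gamma$ small enough, $\mu(E)=\nu(f_c(E\cap S))$ defines a non-zero absolutely continuous measure, whose support is thus infinite. If $v$ and $v'$ are distinct suffixes of $c$, say $v=uv'$, then the equation $f_v(y)=f_{v'}(y)$ has at most one solution, because $f_u$ has only one fixed point. We can therefore choose $y_*$ in the support of $\mu$ such that the points $f_v(y_*)$, for $v$ a suffix of $c$, are pairwise distinct. We then choose $\delta_0$ so small that $D=B(y_*,2\delta_0)$ has its closure in $\Int X$ and the corresponding sets $f_v(D)$ are pairwise disjoint. Property (ii) holds, since $y_*$ lies in the support of $\mu$.

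Given $h$, let $\widehat h$ be the diffeomorphism of $X$ equal to $f_e\circ h\circ f_e^{-1}$ on $f_e(D)$ and to the identity elsewhere. We set $\widetilde f_i=f_i\circ\widehat h$ for all $i$. Then $\widetilde\Phi\to\Phi$ as $h\to\id$. Since $f_e(D)$ is disjoint from $\Omega$, we have $\widetilde f_a=f_a$ on $Y$ for every $a\in\cA$.

Next, we follow a point $y\in D$ along the word $c$, read from the right. By the disjointness of the sets $f_v(D)$, the map $\widehat h$ acts exactly once, when it replaces $f_e(y)$ by $f_e(h(y))$. Hence $\widetilde f_c=f_c\circ h$ on $D$. Finally, $c$ begins with a word of $\cA$, so $f_c(X)\subset Y$, and \eqref{eq:deformed} follows.
\end{proof}

\section{From the density to the covering property}\label{sec:random}

We keep the objects given by Proposition~\ref{prop:branch}. Our aim is the following statement.

\begin{prop}\label{prop:random}
There is a diffeomorphism $h$ as in Proposition~{\rm\ref{prop:branch}(iii)} for which $\widetilde\Phi$ has the covering property.
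\end{prop}

We first fix the constants. Define $\alpha\in(0,1/4]$ by
\[
4\alpha=\nu\bigl(f_c(S\cap B(y_*,\delta_0))\bigr).
\]
Let $M\geq2$ be such that $\|(Df_w)^{-1}\|<M$ on $X$ for all $w\in\cA\cup\{c\}$. This bound remains true for the systems close to $\Phi$. Let $C_d=2^{d^2}/\vol X$, and choose $\eta>0$ such that
\begin{equation}\label{eq:eta}
(2C_d\eta)^\alpha<M^{-3d}.
\end{equation}
All the other parameters are functions of a single integer $m$, which will be taken large:
\[
\eps=\lambda^{m/2},\qquad\beta=\eps^{1/(r+1)},\qquad n=2m^3,\qquad\delta=\lambda^mM^{-n}.
\]
The deformation will have amplitude $\eps$ and will vary on the scale $\beta$. We shall follow orbits for $n$ steps, and the set $R$ will be a $\delta$-neighbourhood.

\subsection{Useful times along an orbit}

We introduce the set of points near which $S$ is almost full at the scale $\eps$:
\[
E=\bigl\{y\in B(y_*,\delta_0):\vol\bigl(B(y,2\eps)\setminus S\bigr)\leq\eta\eps^d\bigr\}.
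\]
By the Lebesgue density theorem, almost every point of $S\cap B(y_*,\delta_0)$ belongs to $E$ for all large $m$. Since $\nu$ is absolutely continuous, Fatou's lemma gives, for large $m$,
\begin{equation}\label{eq:E}
\nu\bigl(f_c(E)\bigr)\geq3\alpha.
\end{equation}

For $\omega\in\cA^\dN$ and $j\geq0$, we now write $x_j=\pi(\omega_{j+1}\omega_{j+2}\cdots)$. We say that a time $j\in\{1,\ldots,n\}$ is \emph{useful} for $\omega$ if
\begin{equation}\label{eq:useful}
\dist\bigl(x_j,f_c(E)\bigr)\leq2\lambda^m\qquad\text{and}\qquad|x_j-x_k|>3\sqrt d\,\beta\quad\text{for all }j<k\leq n.
\end{equation}

\begin{lem}\label{lem:useful}
Let $\omega$ have independent coordinates of law $(p_a)$. For large $m$, the probability that $\omega$ has fewer than $\alpha n$ useful times is at most $2m\exp(-\alpha m^2/4)$.
\end{lem}

\begin{proof}
Let $\cF_j$ be the $\sigma$-field generated by $\omega_{j+1},\omega_{j+2},\ldots$ The event that $j$ is useful belongs to $\cF_j$. We claim that for large $m$ and all $1\leq j\leq n$,
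\begin{equation}\label{eq:conditional}
\dP(j\text{ is useful}\mid\cF_{j+2m})\geq2\alpha.
\end{equation}
We take $m$ so large that $4\lambda^m\leq\sqrt d\,\beta$. We also set
\[
\zeta=\sup_{z\in\dR^d}\nu\Bigl(\overline B\bigl(z,4\sqrt d\,\beta/(1-\lambda)\bigr)\Bigr).
\]
As $\rho\in L^2$, the Cauchy--Schwarz inequality gives $\zeta=O(\beta^{d/2})$. In particular, $n\zeta\to0$ as $m\to\infty$.

Let $\widehat\omega$ be obtained from $\omega$ by resampling independently all the coordinates of index larger than $j+2m$, and let $\widehat x_k$ be the associated points. The sequence $\widehat\omega$ has the law of $\omega$ and is independent of $\cF_{j+2m}$. Moreover, $|\widehat x_k-x_k|\leq2\lambda^m$ for $k\leq j+m$. The first condition in \eqref{eq:useful} holds as soon as $\widehat x_j\in f_c(E)$. By \eqref{eq:E}, its conditional probability is thus at least $3\alpha$.

Consider the second condition for a given $k$. If $j<k\leq j+m$, its failure implies
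\[
\bigl|f_{\omega_{j+1}\cdots\omega_k}(\widehat x_k)-\widehat x_k\bigr|\leq4\sqrt d\,\beta.
\]
Then $\widehat x_k$ lies within distance $4\sqrt d\,\beta/(1-\lambda)$ of the fixed point of $f_{\omega_{j+1}\cdots\omega_k}$. The point $\widehat x_k$ has law $\nu$ and is independent of this map, and the pair is independent of $\cF_{j+2m}$. So the conditional probability of failure is at most $\zeta$.

If $k>j+m$, then $x_k$ is $\cF_{j+m}$-measurable. By resampling the coordinates of index larger than $j+m$, we see that $x_j$ is within distance $2\lambda^m$ of a point of law $\nu$ which is independent of $\cF_{j+m}$. The probability of failure given $\cF_{j+m}$, and hence given $\cF_{j+2m}$, is again at most $\zeta$. The left-hand side of \eqref{eq:conditional} is therefore at least $3\alpha-n\zeta$, which proves the claim.

We split $\{1,\ldots,n\}$ into its $2m$ residue classes modulo $2m$, each of cardinality $m^2$. Going through one class in decreasing order and using \eqref{eq:conditional}, we find that its number of useful times stochastically dominates a binomial variable with parameters $(m^2,2\alpha)$. By Chernoff's bound, this number is less than $\alpha m^2$ with probability at most $\exp(-\alpha m^2/4)$. A union bound over the classes concludes the proof.
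\end{proof}

Let $G\subset K$ be the closure of the set of points $\pi(\omega)$ such that $\omega$ has at least $\alpha n$ useful times. Since $\rho\geq\gamma$ on $S$, Lemma~\ref{lem:useful} yields, for large $m$,
\[
\vol(S\setminus G)\leq\frac{2m}{\gamma}\exp(-\alpha m^2/4)\leq\eta\eps^d.
\]
Together with the definition of $E$, this gives
\begin{equation}\label{eq:target}
\vol\bigl(B(y,\eps)\setminus G\bigr)\leq2\eta\eps^d\qquad\text{whenever }\dist(y,E)<\eps.
\end{equation}
Our candidate for \eqref{eq:covering} is
\[
R=\{x\in\dR^d:\dist(x,G)\leq\delta\}.
\]
For large $m$, it is a non-empty compact subset of $\Int X$.

\subsection{The random deformation}

\begin{proof}[Proof of Proposition~\ref{prop:random}]
The proof has four steps. Throughout, $m$ is sufficiently large.

\medskip
\textit{Step 1: Definition of $h$.}
Let $\chi\geq0$ be a smooth function supported in $(-1,1)^d$, with $\sum_{q\in\dZ^d}\chi(\cdot-q)=1$. Let $(\xi_q)$ be independent and uniform in $B(0,\eps)$, and set
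\[
g(y)=y+\sum_{q\in\dZ^d:\ |\beta q-y_*|\leq3\delta_0/2}\chi(y/\beta-q)\,\xi_q.
\]
The map $g-\id$ is compactly supported in $D$. Its $C^r$ norm is $O(\eps\beta^{-r})=O(\beta)$, uniformly in $(\xi_q)$. Hence $g$ is a diffeomorphism of $D$, and $h=g^{-1}$ tends to the identity in $C^r$ as $m\to\infty$. In particular, for every value of $(\xi_q)$, the system $\widetilde\Phi$ is defined, belongs to $\cU$, and satisfies $\|(D\widetilde f_w)^{-1}\|\leq M$ for $w\in\cA\cup\{c\}$.

Let $y$ satisfy $\dist(y,E)<\eps$. Then $g(y)-y$ is a convex combination of at most $2^d$ of the $\xi_q$, and one of the coefficients is at least $2^{-d}$. Thus $g(y)$ takes its values in $B(y,\eps)$ and has a density bounded by $C_d\eps^{-d}$. By \eqref{eq:target},
\begin{equation}\label{eq:one-trial}
\dP\bigl(g(y)\notin G\bigr)\leq2C_d\eta.
\end{equation}
Furthermore, the values of $g$ at points which are pairwise at distance at least $2\sqrt d\,\beta$ are independent, since they involve disjoint sets of variables $\xi_q$.

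\medskip
\textit{Step 2: The trials attached to a point.}
Let $x\in R$. Choose a sequence $\omega$ with at least $\alpha n$ useful times such that $|x-\pi(\omega)|<2\delta$. Let $j$ be one of these times. Since $\pi(\omega)=f_{\omega_1\cdots\omega_j}(x_j)$ and $j\leq n$, \eqref{eq:open} provides a point $x'_j$ with
\[
x=f_{\omega_1\cdots\omega_j}(x'_j)\qquad\text{and}\qquad|x'_j-x_j|<2\lambda^m.
\]
By \eqref{eq:useful}, the point $x'_j$ is at distance less than $4\lambda^m$ from a point of $f_c(E)$. A second application of \eqref{eq:open} gives $y_j\in D$ with
\[
x'_j=f_c(y_j)\qquad\text{and}\qquad\dist(y_j,E)<4M\lambda^m\leq\eps.
\]
In both applications, the ball involved is contained in $X$, since its centre lies in the compact set $K\cup\overline D\subset\Int X$ and its radius tends to $0$.

The points $y_j$ do not depend on $(\xi_q)$. If $j<k$ are useful, then, $f_c$ being a contraction,
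\[
|y_j-y_k|\geq|x'_j-x'_k|\geq3\sqrt d\,\beta-4\lambda^m\geq2\sqrt d\,\beta.
\]
We say that $x$ \emph{succeeds} if $g(y_j)\in G$ for some useful time $j$. By \eqref{eq:one-trial} and independence,
\begin{equation}\label{eq:failure}
\dP(x\text{ does not succeed})\leq(2C_d\eta)^{\alpha n}.
\end{equation}

\medskip
\textit{Step 3: A success covers a ball.}
Assume that $x$ succeeds at time $j$. Let $z=g(y_j)\in G\cap D$ and $W=\omega_1\cdots\omega_jc$. By \eqref{eq:deformed},
\[
\widetilde f_W(z)=f_{\omega_1\cdots\omega_j}\bigl(f_c(h(z))\bigr)=f_{\omega_1\cdots\omega_j}\bigl(f_c(y_j)\bigr)=x.
\]
We have $B(z,\delta)\subset\Int R$ and $\|(D\widetilde f_W)^{-1}\|\leq M^{n+1}$. Therefore \eqref{eq:open} gives
\begin{equation}\label{eq:ball}
B(x,\delta')\subset\widetilde f_W(\Int R),\qquad\text{where }\delta'=\delta M^{-n-1}.
\end{equation}

\medskip
\textit{Step 4: The union bound.}
Let $\cN$ be a maximal subset of $R$ whose points are pairwise at distance at least $\delta'$. The balls $B(x,\delta')$, $x\in\cN$, cover $R$. Since $\delta'=\lambda^mM^{-2n-1}$ and $n=2m^3$, we have
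\[
\#\cN\leq(3/\delta')^d\leq M^{3dn}.
\]
By \eqref{eq:failure} and \eqref{eq:eta}, the probability that some point of $\cN$ does not succeed is at most
\[
\bigl(M^{3d}(2C_d\eta)^\alpha\bigr)^n<1.
\]
Hence there is a value of $(\xi_q)$ for which all the points of $\cN$ succeed. For this value, \eqref{eq:ball} shows that $R$ is covered by finitely many sets $\widetilde f_W(\Int R)$, which is the covering property.
\end{proof}

\subsection{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The set $\{P>0\}$ is open because $P$ is continuous, and the covering property is open by Lemma~\ref{lem:covering}. For $r<\infty$, Propositions~\ref{prop:branch} and \ref{prop:random} show that every non-empty open subset of $\{P>0\}$ contains a $C^\infty$ system with the covering property. The case $r=\infty$ follows, since every neighbourhood in $\cI^\infty$ contains the trace of a $C^k$ neighbourhood for some finite $k$.
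\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
We take the union of $\{P<0\}$ and of the set of systems with $P>0$ which have the covering property. It is open. The systems of the second kind satisfy the second alternative, by Lemma~\ref{lem:covering}.

Assume that $P(\Phi)<0$, and let $\delta_1=\dist(K,\partial X)$. By \eqref{eq:open}, the $\delta_1L^{-n}$-neighbourhood of $K$ is covered by the cylinders of generation $n$. Its volume is thus at most $\exp(nP(\Phi)+o(n))$, and the upper box dimension of $K$ is at most $d+P(\Phi)/\log L<d$.

In view of Theorem~\ref{thm:main}, it remains to show that $\{P\neq0\}$ is dense. We use Ruelle's theorem \cite{Ru} that the topological pressure of the full shift is a real-analytic function on each Banach space of H\"older potentials. Let $\Phi$ be a polynomial system. For $0<s<1$, let $\Phi_s$ consist of the maps $f_{i,s}(x)=f_i(sx)$, and let $\pi_s$ be its coding map. Then $P(\Phi_s)$ is the topological pressure of the potential
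\[
\psi_s(w)=\log\bigl|\det Df_{w_1,s}\bigl(\pi_s(w_2w_3\cdots)\bigr)\bigr|.
\]
For complex $s$ close to a given $s_0\in(0,1)$, the $f_{i,s}$ are uniform contractions of a small convex complex neighbourhood of $X$, on which $\log|\det Df_{i,s}|$ has a bounded extension, holomorphic in $(s,x)$. Hence $\psi_s(w)$ extends holomorphically in $s$, with a uniform H\"older bound in $w$. By Cauchy's formula, $s\mapsto\psi_s$ is analytic with values in a H\"older space.

It follows that $s\mapsto P(\Phi_s)$ is real-analytic on $(0,1)$. It is not identically zero, because $P(\Phi_s)\leq\log N+d\log s$. So $P(\Phi_s)\neq0$ for some $s$ arbitrarily close to $1$. Since $\Phi_s\to\Phi$ as $s\to1$ and polynomial systems are dense, the proof is complete.
\end{proof}

\begin{rk}
Our perturbations are localized, and they involve an unbounded number of parameters. The argument therefore does not settle the corresponding questions inside the finite-dimensional spaces of self-similar or affine systems, or for the topology of uniform convergence on a fixed complex neighbourhood of $X$.
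\end{rk}

\small
\begin{thebibliography}{99}

\bibitem{AMZ} H.~Ara\'ujo, C.~G.~Moreira and A.~Zamudio Espinosa. Stable intersections of regular conformal Cantor sets with large Hausdorff dimensions. \emph{Adv. Math.}, 2023.

\bibitem{ACW} A.~Avila, S.~Crovisier and A.~Wilkinson. $C^1$ density of stable ergodicity. \emph{Adv. Math.}, 379, 2021.

\bibitem{BKT} B.~B\'ar\'any, I.~Kolossv\'ary and S.~Troscheit. On exponential separation of analytic self-conformal sets on the real line. arXiv:2509.07888.

\bibitem{BCP} P.~Berger, S.~Crovisier and E.~Pujals. Iterated functions systems, blenders, and parablenders. In \emph{Recent Developments in Fractals and Related Fields}. Birkh\"auser, 2017.

\bibitem{Bi} S.~Biebler. Almost blenders and parablenders. \emph{Ergodic Theory Dynam. Systems}, 43, 2023.

\bibitem{BD} C.~Bonatti and L.~J.~D\'iaz. Persistent nonhyperbolic transitive diffeomorphisms. \emph{Ann. of Math.}, 143:357--396, 1996.

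\bibitem{CJPPS} M.~Cs\"ornyei, T.~Jordan, M.~Pollicott, D.~Preiss and B.~Solomyak. Positive-measure self-similar sets without interior. \emph{Ergodic Theory Dynam. Systems}, 26:755--758, 2006.

\bibitem{DSSS} M.~Dekking, K.~Simon, B.~Sz\'ekely and N.~Szekeres. The interior of randomly perturbed self-similar sets on the line. \emph{Adv. Math.}, 448, 2024.

\bibitem{FF} D.-J.~Feng and Z.~Feng. Typical self-affine sets with non-empty interior. \emph{Asian J. Math.}, 27, 2023.

\bibitem{FS} D.-J.~Feng and K.~Simon. Dimension estimates for $C^1$ iterated function systems and repellers. Part II. \emph{Ergodic Theory Dynam. Systems}, 42, 2022.

\bibitem{Hu} J.~E.~Hutchinson. Fractals and self-similarity. \emph{Indiana Univ. Math. J.}, 30:713--747, 1981.

\bibitem{JPS} T.~Jordan, M.~Pollicott and K.~Simon. Hausdorff dimension for randomly perturbed self affine attractors. \emph{Comm. Math. Phys.}, 270:519--544, 2007.

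\bibitem{LPTX} J.~Li, W.~Pan, Y.~Tong and D.~Xu. Dimensions of surface repellers and attractors of non-linear planar IFSs. arXiv:2608.30744.

\bibitem{MS} C.~G.~Moreira and W.~Silva. On the geometry of horseshoes in higher dimensions. Preprint, 2012.

\bibitem{MY} C.~G.~Moreira and J.-C.~Yoccoz. Stable intersections of regular Cantor sets with large Hausdorff dimensions. \emph{Ann. of Math.}, 154:45--96, 2001.

\bibitem{NP} M.~Nassiri and E.~Pujals. Robust transitivity in Hamiltonian dynamics. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 45:191--239, 2012.

\bibitem{Pa} J.~Palis. Homoclinic orbits, hyperbolic dynamics and dimension of Cantor sets. \emph{Contemp. Math.}, 58:203--216, 1987.

\bibitem{PSch} Y.~Peres and W.~Schlag. Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions. \emph{Duke Math. J.}, 102:193--251, 2000.

\bibitem{PS96} Y.~Peres and B.~Solomyak. Absolute continuity of Bernoulli convolutions, a simple proof. \emph{Math. Res. Lett.}, 3:231--239, 1996.

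\bibitem{PS00} Y.~Peres and B.~Solomyak. Problems on self-similar sets and self-affine sets: an update. In \emph{Fractal Geometry and Stochastics II}, pages 95--106. Birkh\"auser, 2000.

\bibitem{PoS} M.~Pollicott and K.~Simon. The Hausdorff dimension of $\lambda$-expansions with deleted digits. \emph{Trans. Amer. Math. Soc.}, 347:967--983, 1995.

\bibitem{Ra} A.~Rapaport. Dimension of self-conformal measures associated to an exponentially separated analytic IFS on $\dR$. arXiv:2412.16753.

\bibitem{Ru} D.~Ruelle. \emph{Thermodynamic Formalism}. Addison-Wesley, 1978.

\bibitem{Ts} M.~Tsujii. Fat solenoidal attractors. \emph{Nonlinearity}, 14:1011--1027, 2001.

\end{thebibliography}

\end{document}
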